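\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\obj}{\mathcal{OBJ}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Almost-Linear Runtime Guarantees\\ for Regression Problems on Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The grouped least squares problem asks to minimize a sum of $k$ Euclidean norms.
When the norms come from graphs, it covers isotropic total variation, group LASSO denoising and convex clustering.
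Chin, M\k{a}dry, Miller and Peng solved instances with $m$ edges to relative error $\epsilon$ in $\tilde O(mk^{1/3}\epsilon^{-8/3})$ time.

We give a deterministic algorithm that takes $m^{1+o(1)}\epsilon^{-1/2}$ time, for polynomially bounded weights and for any number and size of groups.
It is an accelerated method of multipliers whose subproblems are solved with dynamic min-ratio cycles.
Each subproblem can be badly conditioned, but we show that each group is rarely responsible for this.

We also show that an exponent smaller than $1/2$, even for groups of two edges, would improve on the conjugate gradient bound for general sparse linear systems.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A standard way to recover a signal from noisy measurements is to minimize a penalty that tolerates a few large jumps and suppresses many small ones.
Total variation \cite{ROF92}, the LASSO \cite{Tib96} and the group LASSO \cite{YL06} all work this way.
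Chin, M\k{a}dry, Miller and Peng \cite{CMMP13} placed these objectives in one framework, the \textbf{grouped least squares problem}:
\[
\min_x\ \sum_{i=1}^k \|x-s_i\|_{L_i}, \qquad\text{where } \|x\|_L=\sqrt{x^TLx}.
\]
In imaging and clustering the matrices $L_i$ are graph Laplacians, or more generally symmetric diagonally dominant (SDD).
Let $m$ be their total number of nonzero entries.
With one group the problem is an electrical flow computation, and with one edge in each group it includes minimum cut.
Chin et al.\ gave a $(1+\epsilon)$-approximation in $\tilde O(mk^{1/3}\epsilon^{-8/3})$ time, and asked for faster algorithms with better error guarantees when $k$ is large.

Both of these special cases can now be solved to high accuracy in almost-linear time \cite{ST14,CKLPPS22}.
The general problem poses two further difficulties.
First, a large group ties together edges that may lie anywhere in the graph.
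Algorithms based on least squares pay for this with a power of $k$, and algorithms based on flows pay with a power of the group size.
Second, the objective is not smooth, and the flow-based approximation algorithms need at least $1/\epsilon$ iterations even when the groups are small.

We overcome both difficulties.
Our main result, Theorem~\ref{thm:main}, is a deterministic algorithm that solves the problem for SDD matrices in time
\[
m^{1+o(1)}\,\epsilon^{-1/2}.
\]
To our knowledge, no almost-linear bound was previously published for weighted groups of unrestricted size, even for constant $\epsilon$.
We also know of no earlier bound of the form $m^{1+o(1)}\epsilon^{-\xi}$ with $\xi<1$, even for groups of two edges.

There is a concrete obstacle to lowering the exponent further.
In Appendix~\ref{sec:systems} we show that groups of two edges already encode arbitrary linear equations.

\begin{fact}
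\label{fact:systems}
Let $M$ be a matrix with $N$ nonzero entries, all in $[-1,1]$, and suppose that $Mx=q$ has a solution with $\|x\|_\infty\le1$.
In $O(N)$ time one can build a grouped least squares instance on a graph, with two edges per group, such that for $\epsilon\le1$ every $(1+\epsilon)$-approximate solution gives an $x$ with $\|Mx-q\|_1\le 8\sqrt{\epsilon}\,N$.
\end{fact}

If $M$ has $O(1)$ nonzero entries in each row and column, conjugate gradient reaches error $\delta N$ in $O(N/\delta)$ time.
A running time of $m^{1+o(1)}\epsilon^{-\xi}$ for grouped least squares would reach it in $N^{1+o(1)}\delta^{-2\xi}$ time.
So any $\xi<1/2$ would improve the exponent of conjugate gradient on matrices that have no graph structure.
This is evidence that our bound is the right one; it is not an unconditional lower bound.

Our algorithm works on the dual problem, which asks for a circulation whose restriction to each group lies in a ball.
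An accelerated method of multipliers reduces this to about $\epsilon^{-1/2}$ problems with exponential penalties.
The penalties are so sharp that each of these problems can have condition number about $\epsilon^{-1/2}$, which would cancel the gain from acceleration.
We recover the gain in two steps.
We first use the min-ratio cycle data structure of \cite{CKLMP24} to build a solver that pays for the conditioning of each group separately.
We then choose the multiplier updates so that these payments, summed over the whole run, are $\tilde O(\epsilon^{-1/2})$ per edge.

Section~\ref{sec:background} formulates the problem and states the tools that we cite.
Section~\ref{sec:applications} gives applications, and Section~\ref{sec:previous} discusses earlier algorithms.
Section~\ref{sec:algo} presents the algorithm and its guarantees.
The proofs are in the appendices.

\section{Background and Formulations}
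\label{sec:background}

The total variation objective of Rudin, Osher and Fatemi has two kinds of terms.
A squared fidelity term keeps the output close to the noisy image.
Each pixel then contributes the Euclidean norm of its differences with its neighbors.
Every difference is an edge of a graph, and so is every fidelity term once we add a ground vertex.
This leads to the following formulation, in which one group may be squared.

\begin{definition}
\label{def:problem}
A \textbf{graph instance} of grouped least squares consists of a multigraph with $m$ edges and edge-vertex incidence matrix $B$, a positive diagonal matrix $C$, a vector $b\in\R^m$, and a partition of the edges into groups $S_0,S_1,\dots,S_k$, of which only $S_0$ may be empty.
With $r=b-CBx$, the goal is to minimize
\[
\obj(x)=\|r_0\|^2+\sum_{i=1}^k\|r_i\|.
\]
\end{definition}

Here $r_i$ is the restriction of $r$ to $S_i$, and $\|\cdot\|$ is the Euclidean norm.
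We write $m_i=|S_i|$, and $\opt$ for the minimum.
The index $e$ always denotes an edge, and sums over $i$ run from $1$ to $k$ unless stated otherwise.
Overlapping groups are represented by parallel edges.
Appendix~\ref{sec:variants} converts general SDD matrices to this form.

An instance is \emph{polynomially bounded} if, for a constant $d$, both $\opt$ and the diagonal entries of $C$ lie in $[m^{-d},m^d]$, and $\|b\|_\infty\le m^d$.
Running times count arithmetic operations on reals, including exponentials and square roots.

\subsection{Quadratic Minimization and the Dual Flow Problem}

Let $\cF=\{f\in\R^m: B^TCf=0\}$, so that $f\in\cF$ exactly when $Cf$ is a circulation.
Define
\[
\val(f)=b^Tf-\tfrac14\|f_0\|^2,\qquad v_i(f)=\|f_i\|^2-1\quad(1\le i\le k).
\]
The dual problem is to maximize $\val(f)$ over $f\in\cF$ subject to $v(f)\le0$.
For $a\ge0$ and positive weights $W\in\R^k$, its Lagrangian relaxation has value
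\[
\cE(a,W)=\max_{f\in\cF}\ \big\{a\cdot\val(f)-\ip{W}{v(f)}\big\}.
\]

\begin{lemma}
\label{lem:duality}
\begin{enumerate}
\item There is a vector $w^*\ge0$ with $\sum_iw^*_i\le\opt/2$ such that $\val(f)\le\opt+\ip{w^*}{v(f)}$ for all $f\in\cF$.
\item $\cE(a,W)\ge\sum_iW_i$, with equality if $a=0$.
\item If $a>0$ and $w=W/a$, then
\begin{equation}
\label{eq:quad}
\frac{\cE(a,W)}{a}=\min_x\ \Big\{\|r_0\|^2+\sum_i\Big(\frac{\|r_i\|^2}{4w_i}+w_i\Big)\Big\},
\end{equation}
and the expression in braces is at least $\obj(x)$ for every $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r^*$ be an optimal residual and put $w_i^*=\|r_i^*\|/2$.
For $f\in\cF$ we have
\[
b^Tf=(r^*)^Tf\le\|r_0^*\|^2+\tfrac14\|f_0\|^2+\sum_i\|r_i^*\|\cdot\tfrac12\big(1+\|f_i\|^2\big),
\]
which is Part 1.
For Part 2, take $f=0$.
Part 3 follows from the duality of least squares, $\max_{f\in\cF}\{b^Tf-\sum_e\rho_ef_e^2\}=\min_x\sum_er_e^2/(4\rho_e)$, and from $t^2/(4w)+w\ge t$.
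\end{proof}

Thus it suffices to find weights for which $\cE(a,W)/a$ is close to $\opt$.
Minimizing \eqref{eq:quad} then amounts to one Laplacian system.
Such a system can be solved deterministically, to relative error $\delta$ in the norm of the matrix, in $m^{1+o(1)}\log(1/\delta)$ time \cite{CGLNPS20}.

\subsection{Dynamic Min-Ratio Cycles}

Our other tool maintains a circulation and repeatedly improves it along cycles.

\begin{theorem}[Chen, Kyng, Liu, Meierhans and Probst Gutenberg {\cite[Section 3]{CKLMP24}}]
\label{thm:ds}
There are $\kappa=m^{-o(1)}\le1$ and a deterministic data structure with the following behavior.
It is given a graph with $m$ edges, a circulation $f$, lengths $\ell$, gradients $g$ and a threshold $\tau$.
The lengths, the nonzero $|g_e|$ and $\tau$ must lie between $m^{-O(1)}$ and $m^{O(1)}$.
It supports three operations.
\begin{itemize}
\item \textsc{Read}$(e)$ returns $f_e$.
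\item \textsc{Update}$(e)$ replaces $\ell_e$ and $g_e$ by new values.
\item \textsc{Step} does one of two things.
It may certify that $g^T\Delta\ge-\sum_e\ell_e|\Delta_e|$ for every circulation $\Delta$.
Otherwise it adds to $f$ a circulation $\Delta$ with
\[
g^T\Delta=-\kappa\tau\qquad\text{and}\qquad\sum_e\ell_e|\Delta_e|\le\tau,
\]
and reports a set of edges.
This set contains each edge $e$ whose flow has changed by more than $\tau/\ell_e$ since $e$ was last updated or reported.
\end{itemize}
Any $s$ calls to \textsc{Step} report $s\cdot m^{o(1)}$ edges in total, and any $N$ operations take $(m+N)m^{o(1)}$ time.
\end{theorem}

This statement combines two components of \cite{CKLMP24}.
Their fully dynamic structure accepts changes to arbitrary edges.
It returns an approximate min-ratio cycle as $m^{o(1)}$ edges and paths in a dynamic forest, in which each edge of the graph has $m^{o(1)}$ copies.
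Their flow maintenance (Theorem 3.6 there; see also Definition 3.7) uses link-cut trees to add flow along these paths and to detect the copies that have received much flow.
\textsc{Read} and \textsc{Update} visit the copies of one edge.
A simpler min-ratio cycle structure is given in \cite{KMPS26}.
We apply the theorem to $\cF$ instead of circulations, by dividing $\ell_e$ and $g_e$ by $C_{ee}$.

\section{Applications}
\label{sec:applications}

The following bounds are instances of Theorem~\ref{thm:main}, for polynomially bounded data.

\subsection{Total Variation Minimization}

Isotropic total variation has one group for each pixel, and the fidelity term is $S_0$.
We obtain relative error $\epsilon$ in $m^{1+o(1)}\epsilon^{-1/2}$ time on any weighted graph.
This includes volumes, non-local models with large neighborhoods, and color images whose channels share a group.
The fidelity term plays no role in the convergence rate.
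The same bound therefore holds for $\ell_1$ fidelity and for inpainting, where the objective is not strongly convex.

\subsection{Clustering}

The clustering objective of Hocking et al.\ \cite{HJBV11} for points $s_1,\dots,s_n\in\R^D$ is
\[
\sum_u\|x_u-s_u\|^2+\sum_{u<v}w_{uv}\|x_u-x_v\|.
\]
Each pair of points gives a group of $D$ edges.
Our running time is $(Dn^2)^{1+o(1)}\epsilon^{-1/2}$, compared with $\tilde O(Dn^{8/3}\epsilon^{-8/3})$ in \cite{CMMP13}.

\subsection{Grouped Flows}

Suppose that the capacity constraints of an undirected $s$-$t$ flow $\phi$ have the form $\sum_{e\in S_i}(\phi_e/C_{ee})^2\le1$.
Add an edge from $t$ to $s$ in a group of its own, set its entries of $C$ and $b$ to one large number, and put $b=0$ elsewhere.
The dual problem is then to maximize the flow.
Since our algorithm returns a feasible dual solution, it approximates this maximum within $1+\epsilon$ in $m^{1+o(1)}\epsilon^{-1/2}$ time.

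\section{Previous Algorithmic Results}
\label{sec:previous}

\subsection{Reweighted Least Squares}

The algorithm of \cite{CMMP13} adapts the electrical flow method of Christiano et al.\ \cite{CKMST11} and solves $\tilde O(k^{1/3}\epsilon^{-8/3})$ linear systems.
For $\ell_1$ and $\ell_\infty$ regression, the leading term was later improved to $m^{1/3}\epsilon^{-2/3}$ \cite{EV19,CJJ20}.
For $\ell_\infty$ regression, $m$ can be replaced by the rank \cite{JLS22}, and Manoj and Patel \cite{MP26} extend this to a maximum of Euclidean norms.
These algorithms apply to arbitrary matrices, whereas ours needs a graph.
On graphs, they retain a polynomial factor beyond linear time.

\subsection{Second-order Cone Programming}

Interior point methods need $\tilde O(\sqrt k\log(1/\epsilon))$ iterations \cite{GY05,CMMP13}, but their linear systems are not Laplacians.
Kyng and Zhang \cite{KZ17} showed that the systems arising from total variation are as hard as general ones.
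Fact~\ref{fact:systems} is in the same spirit, and concerns the optimization problem itself.

\subsection{Flow Algorithms}

Kyng, Peng, Sachdeva and Wang \cite{KPSW19} approximate isotropic total variation on unit weighted graphs in $m^{1+o(1)}\mathrm{poly}(1/\epsilon)$ time.
Their oracle bounds the flow on single edges, which controls the norm of a group when the group is small.
For the related multicommodity flow problem, Sherman \cite{She17} and Chen, Graur and Sidford \cite{CGS25} obtain running times proportional to $1/\epsilon$.

Chen et al.\ \cite{CKLPPS22} minimize convex flow objectives that are separable over edges to high accuracy in almost-linear time.
This settles the case of one edge per group.
Our inner routine follows their idea of descending along min-ratio cycles while updating gradients lazily.
The new ingredient there is a choice of lengths that handles a nonseparable group of any size.

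\subsection{First Order and Multiplier Methods}

Smoothing \cite{Nes05} gives error $O(1/T)$ after $T$ iterations, and a strongly convex fidelity term improves this to $O(1/T^2)$ \cite{CP11}.
The hidden constants depend on the weights and on the size of the solution, so these are not bounds on relative error in terms of $m$ alone.

Our outer loop is a variant of the exponential method of multipliers \cite{TB93}, accelerated in the manner of \cite{Gul92,AT06,YH20}.
The $1/T^2$ rate of such schemes is known, and it counts subproblems without regard to their cost.
Adding a logarithmic barrier to an entropy-like regularizer, in order to stabilize small weights, is a device from online learning \cite{BCL18}.
Our contribution is to bound the total cost of the subproblems.

\section{Solving Grouped Least Squares Using Min-Ratio Cycles}
\label{sec:algo}

The algorithm has an inner routine for penalized flow problems and an outer loop that chooses the penalties.
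They are analyzed in Appendices~\ref{sec:descend} and~\ref{sec:accel}.

\subsection{Minimizing Exponential Penalties}

The inner routine receives a vector $\beta$, positive numbers $\omega_0$ and $\omega_i,\gamma_i,\lambda_i$ for $1\le i\le k$, and a tolerance $\mu>0$.
It decreases the convex function
\begin{equation}
\label{eq:F}
F(f)=-\beta^Tf+\omega_0\|f_0\|^2+\sum_i\Big(\omega_iv_i(f)+\frac{\gamma_i}{\lambda_i}\big(\ee^{\lambda_iv_i(f)}-1\big)\Big)
\end{equation}
over $\cF$.
Define
\[
w_i(f)=\omega_i+\gamma_i\ee^{\lambda_iv_i(f)},\qquad h_i(f)=\gamma_i\big(1+\ee^{\lambda_iv_i(f)}\big),
\]
and put $w_0=\omega_0$ and $h_0=\lambda_0=0$.
Then $\nabla_eF(f)=-\beta_e+2w_i(f)f_e$ for $e\in S_i$.

A change to one edge changes the gradient on its whole group.
We therefore store an old value of $w_i$, and recompute it only after $m_i$ edges of the group have been reported.
The lengths in Algorithm~\ref{alg:descend} are chosen so that this is often enough.

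\begin{algorithm}[ht]
\caption{$\textsc{Descend}(F,\mu,f^{\mathrm{in}})$}
\label{alg:descend}
To \emph{touch} an edge $e\in S_i$: read $\bar f_e\gets f_e$, and update $e$ with
\[
g_e=-\beta_e+2\bar w_i\bar f_e,\qquad \ell_e=\sqrt{\mu\bar w_i}+\nu_i|\bar f_e|.
\]
To \emph{refresh} a group $i$: read $f_i$, set $\bar w_i\gets w_i(f)$ and $\nu_i\gets\sqrt{\mu m_i\lambda_ih_i(f)}$, and touch all edges of $S_i$.
\begin{algorithmic}[1]
\STATE Start the structure of Theorem~\ref{thm:ds} at $f^{\mathrm{in}}$, with $\tau=\kappa\mu/100$ and all groups refreshed.
\WHILE{\textsc{Step} changes $f$}
\STATE Touch every reported edge.
\STATE Refresh every group $i\ge1$ that has had at least $m_i$ reports since its last refresh.
\ENDWHILE
\RETURN $f$
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:descend}
Suppose that $\mu m_i\lambda_i\le\gamma_i\le3\omega_i$ for all $i\ge1$.
Suppose also that the positive parameters lie between $m^{-O(1)}$ and $m^{O(1)}$, and that $\|\beta\|$, $\|f\|$ and $w_i(f)$ are at most $m^{O(1)}$ for all $f\in\cF$ with $F(f)\le F(f^{\mathrm{in}})$.
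Then \textsc{Descend} runs in time
\[
m^{o(1)}\Big(m+\frac{F(f^{\mathrm{in}})-\min_{\cF}F}{\mu}\Big).
\]
Its output $f$ satisfies $\nabla F(f)^T\Delta+\sum_{i=0}^kw_i(f)\|\Delta_i\|^2\ge-\delta$ for all $\Delta\in\cF$, where
\begin{equation}
\label{eq:delta}
\delta=16\mu\Big(m+\sum_im_i\lambda_i\|f_i\|^2\,\frac{h_i(f)}{w_i(f)}\Big).
\end{equation}
\end{lemma}

In words, $f$ is within $\delta$ of optimal for the quadratic problem defined by its own weights.
The factor that multiplies $m_i$ in \eqref{eq:delta} is essentially the condition number of group $i$.
The error depends on the sum of these factors at the output, and not on their maximum.

\subsection{Accelerated Algorithm}

By rescaling we may assume that $m/2\le\opt\le m$.
The outer loop keeps a step size $\alpha$, the sum $a$ of the earlier step sizes, weights $W$, and a slack $\sigma_i>0$ for each group.
It uses a parameter $p=\Theta(\log m)$, fixed in Appendix~\ref{sec:accel}.
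The slack of a group predicts its next multiplier to be
\[
\zeta_i=m_i\big(\sigma_i^{-1}+\sigma_i^{-p}\big).
\]
For a \emph{sharpness} $\lambda>0$, define
\begin{equation}
\label{eq:Flambda}
F_\lambda(f)=-(a+\alpha)\val(f)+\ip{W}{v(f)}+\frac{\alpha}{\lambda}\sum_i\sigma_i\zeta_i\big(\ee^{\lambda v_i(f)/\sigma_i}-1\big),
\qquad
\mu_\lambda=\frac{\alpha}{256p^2\lambda(\lambda+1)}.
\end{equation}
This has the form \eqref{eq:F}, with $\beta=(a+\alpha)b$, $\omega_0=(a+\alpha)/4$, $\omega_i=W_i$, $\gamma_i=\alpha\zeta_i$ and $\lambda_i=\lambda/\sigma_i$.
The loop is shown in Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\caption{\textsc{AcceleratedGroupedLeastSquares}}
\label{alg:main}
\underline{Input:} A graph instance with $m/2\le\opt\le m$, and an error bound $\epsilon$.

\underline{Output:} Potentials $x$ and a feasible dual solution $\hat f$.
\begin{algorithmic}[1]
\STATE $a\gets0$, $\alpha\gets2p$, and $\sigma_i\gets1$, $W_i\gets4pm_i$ for all $i\ge1$.
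\FOR{$t=1,\dots,T=\lceil10\sqrt{p/\epsilon}\,\rceil$}
\STATE Compute $\zeta$ from $\sigma$. Set $\Lambda\gets2p\alpha$ and $f\gets0$.
\STATE Let $j^*$ be the least integer with $\Lambda(1+1/p)^{-j^*}\le\ee^{-p}$.
\FOR{$j=j^*,j^*-1,\dots,0$}
\STATE $\lambda\gets\Lambda(1+1/p)^{-j}$, and $f\gets\textsc{Descend}(F_\lambda,\mu_\lambda,f)$.
\ENDFOR
\STATE Record $f^{(t)}\gets f$ and $\alpha^{(t)}\gets\alpha$. Let $z_i=\zeta_i\exp(\Lambda v_i(f)/\sigma_i)$.
\STATE $W\gets W+\alpha z$, \ $\sigma\gets\sigma-\alpha v(f)$, \ $a\gets a+\alpha$, \ and then $\alpha\gets\alpha+1$. \label{ln:update}
\ENDFOR
\STATE Find $x$ that minimizes \eqref{eq:quad}, for $w=W/a$, up to additive error $m/a$.
\RETURN $x$ and $\hat f=\frac1{a+1}\sum_t\alpha^{(t)}f^{(t)}$.
\end{algorithmic}
\end{algorithm}

Since $a$ grows quadratically, the error decays like $1/T^2$.
The price is a sharpness $\Lambda$ of order $T$, so an iteration in which every group is badly conditioned costs about $mT$.
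Two counting arguments show that this is far from typical.

First, the exponential term supplies a large share of the weight of a group only when $W_i$ grows by a corresponding factor.
Each $W_i$ can double only $O(\log m)$ times.

Second, the prediction $\zeta_i$ is rarely far from the multiplier $z_i$.
Because of the term $\sigma_i^{-1}$, each bad prediction uses up $\Omega(m_i/p)$ of a potential whose range is $O(pm)$.
This holds however small the weight of the group is.

These arguments concern only the last point of each iteration.
Raising $\lambda$ gradually lets us transfer them to every call to \textsc{Descend}.

\begin{theorem}
\label{thm:main}
There is a deterministic algorithm that, given a polynomially bounded graph instance and $\epsilon\in[m^{-d},1]$, runs in $m^{1+o(1)}\epsilon^{-1/2}$ time and returns $x$ and $\hat f\in\cF$ with $v(\hat f)\le0$ and
\[
\obj(x)\le(1+\epsilon)\val(\hat f)\le(1+\epsilon)\opt.
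\]
\end{theorem}

\begin{corollary}
\label{cor:sdd}
Let $L_0,\dots,L_k$ be SDD matrices with nonnegative diagonals and $m$ nonzero entries in total.
Suppose that they and the vectors $s_0,\dots,s_k$ have integer entries of magnitude $m^{O(1)}$.
For $m^{-O(1)}\le\epsilon\le1$, the objective $\|x-s_0\|_{L_0}^2+\sum_i\|x-s_i\|_{L_i}$ can be minimized within a factor $1+\epsilon$ in deterministic time $m^{1+o(1)}\epsilon^{-1/2}$.
\end{corollary}

\section{Remarks}

The bound of \cite{CMMP13} grows with $k$, which made minimum cut look like the hardest case of grouped least squares.
On graphs the picture is now different.
The number and the sizes of the groups do not matter at any fixed accuracy.
The difficulty lies in the accuracy, and by Fact~\ref{fact:systems} it is already present when each group has two edges.

Our algorithm is not practical, because of the $m^{o(1)}$ factor in Theorem~\ref{thm:ds}.
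All other overheads are polylogarithmic, apart from the final Laplacian solve.
It would be interesting to know whether the same rate can be reached on image grids with a simpler way of finding cycles.
The result also leaves open groups whose matrices are not diagonally dominant, such as those that arise from strongly correlated color channels.

\appendix

\section{Linear Systems as Grouped Least Squares}
\label{sec:systems}

The reduction rests on a simple observation.
The sum of the distances to two points in the plane is minimized exactly on the segment between them.

\begin{proof}[Proof of Fact~\ref{fact:systems}]
Consider an equation $\theta_1x_{j_1}+\dots+\theta_sx_{j_s}=q_*$ of the system.
We may assume $s\ge2$, by splitting a single term into two halves.
Introduce variables $t_1,\dots,t_{s-1}$ for the partial sums, and put $t_0=0$ and $t_s=q_*$.
For $1\le l\le s$ let
\[
\rho=(t_l-t_{l-1},\ -\theta_lx_{j_l})\in\R^2,
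\]
and add $\|(1,-1)+\rho\|+\|(1,-1)-\rho\|$ to the objective.
Once a ground vertex with potential $0$ is added, each of these two norms is a group of two edges.
There are $N'\le2N$ such pairs of groups in all.

Let $\xi$ be the sum of the two coordinates of $\rho$.
Write $\rho_\parallel$ and $\rho_\perp$ for the components of $\rho$ along and across $(1,-1)$, so that $|\rho_\perp|=|\xi|/\sqrt2$.
By the triangle inequality, the pair costs
\[
\|(\sqrt2+\rho_\parallel,\rho_\perp)\|+\|(\sqrt2-\rho_\parallel,\rho_\perp)\|\ \ge\ \sqrt{8+2\xi^2}.
\]
At the promised solution, with the correct partial sums, we have $\rho=(u,-u)$ with $|u|\le1$, and the pair costs exactly $\sqrt8$.
Hence $\opt=\sqrt8\,N'$.

Now take a $(1+\epsilon)$-approximate solution, and let $\bar\xi$ be the average of $|\xi|$ over all pairs.
Jensen's inequality gives $8+2\bar\xi^2\le8(1+\epsilon)^2$, so $\bar\xi\le4\sqrt\epsilon$.
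The values of $\xi$ that belong to one equation add up to its residual.
Therefore $\|Mx-q\|_1\le N'\bar\xi\le8\sqrt\epsilon\,N$.
\end{proof}

The instance is polynomially bounded whenever the nonzero entries of $M$ have magnitude at least $N^{-O(1)}$.

\section{Analysis of the Descent Routine}
\label{sec:descend}

Let $\eta=\kappa/100$, so that $\tau=\eta\mu$.
For $i\ge1$, let $\bar h_i$ and $\bar v_i$ be the values of $h_i$ and $v_i$ at the last refresh of group $i$.
The hypothesis $\mu m_i\lambda_i\le\gamma_i\le3\omega_i$ gives
\begin{equation}
\label{eq:nu}
\mu m_i\lambda_i\ \le\ \nu_i\ \le\ \bar h_i\ \le\ 3\bar w_i.
\end{equation}
We first show that the stored values stay accurate.

\begin{lemma}
\label{lem:stable}
Let $f$ be the flow at a call to \textsc{Step}, or any point of the segment along which that call moves.
Then $w_i(f)$ and $h_i(f)$ are within a factor $2$ of $\bar w_i$ and $\bar h_i$, and every edge satisfies
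\[
\ell_e|f_e-\bar f_e|\le2\tau\qquad\text{and}\qquad|\nabla_eF(f)-g_e|\le40\eta\,\ell_e.
\]
\end{lemma}

\begin{proof}
Reported edges are touched at once, so $\ell_e|f_e-\bar f_e|\le\tau$ before the call.
The call adds at most $\tau$.
This proves the first inequality.

Let $e\in S_i$ with $i\ge1$.
Using $\ell_e\ge\nu_i|\bar f_e|$, $\ell_e^2\ge\mu\bar w_i$ and \eqref{eq:nu}, we get
\[
|f_e^2-\bar f_e^2|\le\frac{4\tau|\bar f_e|}{\ell_e}+\frac{4\tau^2}{\ell_e^2}
\le\frac{4\tau}{\nu_i}+\frac{4\eta\tau}{\bar w_i}\le\frac{5\tau}{\nu_i}.
\]
The change in $\|f_i\|^2$ since the last refresh is a sum of differences of this form.
There is one for each report since that refresh, and there are fewer than $m_i$ of those.
There is one more for each edge, covering the time since it was last touched.
The values $\bar w_i$ and $\nu_i$ were the same throughout, so
\[
\lambda_i|v_i(f)-\bar v_i|\le\frac{10\eta\,\mu m_i\lambda_i}{\nu_i}\le10\eta.
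\]
This gives the claim about factors of $2$.
Since $|\ee^u-1|\le2|u|$ for $|u|\le1$, it also gives
\[
|w_i(f)-\bar w_i|\le2\bar h_i\lambda_i|v_i(f)-\bar v_i|\le\frac{20\eta\,\mu m_i\lambda_i\bar h_i}{\nu_i}=20\eta\,\nu_i.
\]
Both conclusions hold trivially for $i=0$.
Finally,
\[
|\nabla_eF(f)-g_e|\le2w_i(f)|f_e-\bar f_e|+2|\bar f_e|\,|w_i(f)-\bar w_i|
\le8\eta\sqrt{\mu\bar w_i}+40\eta\,\nu_i|\bar f_e|\le40\eta\,\ell_e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:descend}]
To meet the range condition of Theorem~\ref{thm:ds}, we pass $0$ in place of any gradient smaller in magnitude than $\eta\ell_e$.
The error in the gradient is then at most $41\eta\ell_e$.

By Lemma~\ref{lem:stable}, a step $\Delta$ changes $F$ by at most
\[
g^T\Delta+41\eta\sum_e\ell_e|\Delta_e|\le-\kappa\tau+41\eta\tau\le-\kappa\tau/2.
\]
So $F$ decreases, and the lengths and gradients stay in range.
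The number of steps is at most $200\kappa^{-2}(F(f^{\mathrm{in}})-\min F)/\mu$, and the number of reports is at most $m^{o(1)}$ times this.
A refresh of group $i$ uses $O(m_i)$ operations, which we charge to the $m_i$ reports that caused it.
This proves the time bound.

At termination, the certificate and Lemma~\ref{lem:stable} give $\nabla F(f)^T\Delta\ge-2\sum_e\ell_e|\Delta_e|$ for all $\Delta\in\cF$.
Completing the square on each edge,
\[
\nabla F(f)^T\Delta+\sum_{i=0}^kw_i(f)\|\Delta_i\|^2\ \ge\ -\sum_{i=0}^k\sum_{e\in S_i}\frac{\ell_e^2}{w_i(f)}.
\]
By \eqref{eq:nu} we have $\nu_i|f_e-\bar f_e|\le3\bar w_i\cdot2\tau/\sqrt{\mu\bar w_i}\le\sqrt{\mu\bar w_i}$.
Hence $\ell_e\le2\sqrt{\mu\bar w_i}+\nu_i|f_e|$, and
\[
\ell_e^2\le8\mu\bar w_i+2\nu_i^2f_e^2\le16\mu\,w_i(f)+4\mu m_i\lambda_ih_i(f)f_e^2.
\]
Summing over the edges gives \eqref{eq:delta}.
\end{proof}

\section{Analysis of the Accelerated Algorithm}
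\label{sec:accel}

Assume that $m/2\le\opt\le m$, and that $m$ exceeds a constant depending on $d$.
Call the state $(a,\alpha,W,\sigma)$ at the start of an iteration \emph{good} if, for all $i\ge1$,
\begin{equation}
\label{eq:good}
0<\sigma_i\le1+a,\qquad W_i\ge1,\qquad\alpha\zeta_i\le3W_i,\qquad\cE(a,W)\le a\cdot\opt+6pm.
\end{equation}
The initial state is good, since there $W=\alpha\zeta$ and $\cE(0,W)\le4pm$.
We will prove by induction that all states are good.

We now fix $p$.
As long as $p\le m$, the numbers $T$, $\alpha$ and $a$ are bounded by a power of $m$ that depends only on $d$.
In a good state, Part 2 of Lemma~\ref{lem:duality} gives $\sum_iW_i\le(a+6p)m$.
Taking $x=0$ in \eqref{eq:quad}, we see that there is a number $U=m^{O(d)}$, independent of $p$, such that every good state has
\begin{equation}
\label{eq:U}
m+1,\quad 1+a+\alpha,\quad 3\sum_iW_i,\quad \cE(a+\alpha,W+\alpha\zeta)\ \le\ U.
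\end{equation}
Set $p=\lceil2\ln U\rceil$.
Then $7\le p\le m$ and $U\le\ee^{p/2}$.
In a good state $\sigma_i^{-p}\le\zeta_i\le U$, so $\sigma_i\ge1/2$.
We will also use repeatedly that $\sigma_i\zeta_i\ge m_i$.

\subsection{The Cost of One Iteration}

Fix a good state.
Let
\[
\chi(y)=y\ee^y-\ee^y+1=\int_0^ys\ee^s\,ds.
\]
This function is nonnegative, at least $1$ for $y\ge1$, and at least $1/4$ for $y\le-1$.
For positive $z\in\R^k$, define
\begin{align*}
Q(z)&=\sum_i\sigma_i\zeta_i\,\chi\big(\ln(z_i/\zeta_i)\big),\\
\cL_\lambda(f,z)&=-(a+\alpha)\val(f)+\ip{W+\alpha z}{v(f)}-\frac{\alpha}{\lambda}Q(z).
\end{align*}
The quantity $Q(z)$ measures how far $z$ is from the prediction $\zeta$.
Differentiating in $z$ shows that $F_\lambda(f)=\max_z\cL_\lambda(f,z)$, and that the maximum is attained at
\begin{equation}
\label{eq:yz}
z_i=\zeta_i\ee^{y_i},\qquad\text{where } y_i=\lambda v_i(f)/\sigma_i.
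\end{equation}
In particular $F_\lambda(f)$ is nondecreasing in $\lambda$.
We have $F_\lambda(0)\le0$, and for $f\in\cF$, by \eqref{eq:U},
\begin{equation}
\label{eq:coercive}
F_\lambda(f)=\cL_\lambda(f,\zeta)+\frac{\alpha}{\lambda}\sum_i\sigma_i\zeta_i(\ee^{y_i}-1-y_i)
\ \ge\ -U+\frac{\alpha}{\lambda}\sum_i(\ee^{y_i}-1-y_i).
\end{equation}

Consider the output $f$ of the call at sharpness $\lambda$, with $y$ and $z$ as in \eqref{eq:yz}.
Let $\delta_\lambda$ be the quantity in \eqref{eq:delta}, and put
\[
Q_\lambda=Q(z),\qquad J=\sum_im_i\frac{\alpha\zeta_i}{W_i},\qquad R_\lambda=\frac{m}{\lambda+1}+Q_\lambda+J.
\]

\begin{lemma}
\label{lem:call}
In a good state, every call meets the hypotheses of Lemma~\ref{lem:descend}, and its output satisfies the following.
\begin{enumerate}
\item $\cL_\lambda(f',z)\ge\cL_\lambda(f,z)-\delta_\lambda$ for all $f'\in\cF$. Hence $F_\lambda(f)\le\min F_\lambda+\delta_\lambda$.
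\item $y_i\le p$ for all $i$.
\item $\delta_\lambda\le\frac{\alpha}{4p\lambda}R_\lambda$.
\item For $\lambda'=(1+1/p)\lambda$, we have $F_{\lambda'}(f)-\min F_{\lambda'}\le\frac{5\alpha}{p\lambda}R_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mu_\lambda m_i\lambda/\sigma_i\le\alpha m_i/\sigma_i\le\alpha\zeta_i\le3W_i$, which is the main hypothesis of Lemma~\ref{lem:descend}.
We use induction over the calls, and check the polynomial bounds at the end.

\emph{Part 1.}
The function $\cL_\lambda(\cdot,z)$ is a quadratic with weights $w_i(f)$, and its gradient at $f$ is $\nabla F_\lambda(f)$.
So the first claim restates Lemma~\ref{lem:descend}.
The second follows because $F_\lambda\ge\cL_\lambda(\cdot,z)$, with equality at $f$.

\emph{Part 2.}
In \eqref{eq:delta} we have
\begin{equation}
\label{eq:factors}
h_i/w_i\le3,\qquad\lambda_i\|f_i\|^2=\lambda/\sigma_i+y_i\le2\lambda+y_i.
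\end{equation}
Suppose that $y_*=\max_iy_i$ exceeds $p$.
Then $\delta_\lambda\le16\mu_\lambda m(1+6\lambda+3y_*)\le\frac\alpha\lambda m(1+y_*)$.
Part 1 gives $F_\lambda(f)\le F_\lambda(0)+\delta_\lambda\le\delta_\lambda$.
Combining this with \eqref{eq:coercive} and $\lambda/\alpha\le2p$,
\[
\ee^{y_*}\le(m+1)(1+y_*)+2pU\le\ee^{y_*/2}(1+3y_*).
\]
This is false for $y_*\ge7$.

\emph{Part 3.}
By Part 2 and \eqref{eq:factors}, $\lambda_i\|f_i\|^2\le p(\lambda+1)$.
If $y_i\le1$, then $h_i/w_i\le4\alpha\zeta_i/W_i$.
If $y_i>1$, then $m_ih_i/w_i\le3m_i\le3\sigma_i\zeta_i\chi(y_i)$.
So $\sum_im_ih_i/w_i\le4(Q_\lambda+J)$, and
\[
\delta_\lambda\le\frac{\alpha}{16p^2\lambda}\Big(\frac m{\lambda+1}+4p(Q_\lambda+J)\Big)\le\frac\alpha{4p\lambda}R_\lambda.
\]

\emph{Part 4.}
Let $u=1+1/p$.
For $y\le p$ we have $\chi(uy)=u^2\int_0^ys\ee^{s}\ee^{s/p}\,ds\le u^2\ee\,\chi(y)\le4\chi(y)$.
So the maximizer $z'$ of $\cL_{\lambda'}(f,\cdot)$ has $Q(z')\le4Q_\lambda$.
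Therefore
\[
F_{\lambda'}(f)=\cL_\lambda(f,z')+\alpha\Big(\frac1\lambda-\frac1{\lambda'}\Big)Q(z')\le F_\lambda(f)+\frac{4\alpha}{p\lambda}Q_\lambda.
\]
Now use Parts 1 and 3, and $\min F_{\lambda'}\ge\min F_\lambda$.

\emph{Polynomial bounds.}
All positive parameters lie between $\ee^{-O(p)}$ and $\ee^{O(p)}$, and $\ee^p=m^{O(1)}$.
The first call starts at a value at most $0$.
By Parts 2 and 4, each later call starts at a value at most $\ee^{O(p)}$.
On the corresponding sublevel set, \eqref{eq:coercive} gives $y_i\le O(p)$, which bounds $w_i(f)$.
Also $F_\lambda(f)\ge\cL_\lambda(f,\zeta)\ge\|f\|^2-(a+\alpha)b^Tf-2U$, which bounds $\|f\|$.
\end{proof}

The next lemma bounds all calls of an iteration in terms of the last one.

\begin{lemma}
\label{lem:iteration}
An iteration that starts in a good state takes $m^{o(1)}\big(m+\Lambda(Q_\Lambda+J)\big)$ time.
\end{lemma}

\begin{proof}
There are $O(p^2)$ calls.
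The first starts within $U$ of the minimum, by \eqref{eq:coercive}.
It has $\lambda\le\ee^{-p}$, so $U/\mu_\lambda=O(1)$ and it takes $m^{1+o(1)}$ time.
By Lemma~\ref{lem:descend} and Part 4 of Lemma~\ref{lem:call}, the call that follows sharpness $\lambda$ takes $m^{o(1)}(m+(\lambda+1)R_\lambda)$ time.
It remains to bound $R_\lambda$ for $\lambda\le\Lambda/(1+1/p)$.

Let $(f,z)$ and $(f',z')$ belong to the calls at $\lambda$ and at $\Lambda$.
Each of $z$ and $z'$ is an exact maximizer, so Part 1 of Lemma~\ref{lem:call} gives
\begin{align*}
\cL_\lambda(f,z')&\le\cL_\lambda(f,z)\le\cL_\lambda(f',z)+\delta_\lambda,\\
\cL_\Lambda(f',z)&\le\cL_\Lambda(f',z')\le\cL_\Lambda(f,z')+\delta_\Lambda.
\end{align*}
When we add these, only the terms with $Q$ survive:
\[
\alpha\Big(\frac1\lambda-\frac1\Lambda\Big)(Q_\lambda-Q_\Lambda)\le\delta_\lambda+\delta_\Lambda\le\frac{\alpha}{4p\lambda}(R_\lambda+R_\Lambda).
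\]
Since $1/\lambda-1/\Lambda\ge1/(2p\lambda)$, we get $Q_\lambda-Q_\Lambda\le(R_\lambda+R_\Lambda)/2$.
Also $R_\lambda-R_\Lambda\le m/(\lambda+1)+Q_\lambda-Q_\Lambda$.
Together these give $R_\lambda\le2m/(\lambda+1)+3R_\Lambda$, and so
\[
(\lambda+1)R_\lambda\le2m+3(\Lambda+1)R_\Lambda=5m+3(\Lambda+1)(Q_\Lambda+J).\qedhere
\]
\end{proof}

\subsection{The Potential Function}

From now on $f$, $y$ and $z$ belong to the last call of an iteration, and $Q=Q_\Lambda$.
A superscript $+$ marks a value after Line~\ref{ln:update}.
Define
\[
\Phi(\sigma)=\sum_im_i\Big(\frac{\sigma_i^{1-p}}{p-1}-\ln\sigma_i\Big),
\]
so that $\partial\Phi/\partial\sigma_i=-\zeta_i$.

\begin{lemma}
\label{lem:update}
An iteration that starts in a good state satisfies the following.
\begin{enumerate}
\item $\Phi(\sigma^+)-\Phi(\sigma)\le\alpha\ip{z}{v(f)}-\frac{Q}{2p}$.
\item The first three conditions of \eqref{eq:good} hold for the new state, and $W_i^+\le\ee^{2p}$.
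\item $J\le12Q+5\sum_im_i\ln(W_i^+/W_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a group, and regard $\zeta_i(\cdot)$ as a function of the slack.
Since $\Lambda=2p\alpha$ and $y_i\le p$,
\[
\sigma_i^+=\sigma_i\Big(1-\frac{y_i}{2p}\Big)\ge\frac{\sigma_i}2>0.
\]
For $u>0$, the ratio $\zeta_i(u\sigma_i)/\zeta_i(\sigma_i)$ lies between $u^{-1}$ and $u^{-p}$.
Let $\psi(s)=\zeta_i(\sigma_i(1-s/(2p)))$.
It follows that
\begin{equation}
\label{eq:psi}
\psi(s)\le\zeta_i\ee^s\quad\text{for }0\le s\le p,\qquad\psi(s)\ge\zeta_i\ee^s\quad\text{for }s\le0.
\end{equation}

\emph{Part 1.}
For either sign of $y_i$, \eqref{eq:psi} shows that the term of $\Phi$ for group $i$ changes by
\[
\frac{\sigma_i}{2p}\int_0^{y_i}\psi(s)\,ds\le\frac{\sigma_i\zeta_i}{2p}(\ee^{y_i}-1)
=\frac{\sigma_i\zeta_i}{2p}\big(y_i\ee^{y_i}-\chi(y_i)\big)
=\alpha z_iv_i(f)-\frac{\sigma_i\zeta_i\chi(y_i)}{2p}.
\]

\emph{Part 2.}
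As $v_i\ge-1$, we have $\sigma_i^+\le\sigma_i+\alpha\le1+a^+$.
Also $W_i\le W_i^+\le W_i(1+3\ee^p)\le\ee^{2p}$.
It remains to show $\alpha^+\zeta_i^+\le3W_i^+$.
Note that $\alpha^+\le(1+\frac1{2p})\alpha$.

If $y_i\ge-1$, then $\zeta_i^+\le\zeta_i\max\{1,\ee^{y_i}\}\le\ee z_i$ by \eqref{eq:psi}.
So $\alpha^+\zeta_i^+\le(1+\frac1{2p})\ee\,\alpha z_i\le3W_i^+$.

If $y_i<-1$, then $\sigma_i^+\ge(1+\frac1{2p})\sigma_i$, and so $\zeta_i^+\le\zeta_i/(1+\frac1{2p})$.
Hence $\alpha^+\zeta_i^+\le\alpha\zeta_i\le3W_i\le3W_i^+$.

\emph{Part 3.}
Let $u=\alpha\zeta_i/W_i$, which is at most $3$.
If $y_i\ge-1$, then $\ln(W_i^+/W_i)\ge\ln(1+u/\ee)\ge u/5$.
If $y_i<-1$, then $m_iu\le3m_i\le12\sigma_i\zeta_i\chi(y_i)$.
\end{proof}

\begin{lemma}
\label{lem:total}
Every state of the algorithm is good.
After any number of iterations, with $t$ ranging over those iterations,
\begin{equation}
\label{eq:key}
\cE(a,W)+\frac1{4p}\sum_tQ^{(t)}\ \le\ \sum_t\alpha^{(t)}\val(f^{(t)})+5pm\ \le\ a\cdot\opt+6pm.
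\end{equation}
Moreover $\sum_t(Q^{(t)}+J^{(t)})=O(p^2m)$.
\end{lemma}

\begin{proof}
Suppose that all iterations so far started in good states.
For each of them, Part 1 of Lemma~\ref{lem:call} and the definition of $\cE$ give
\[
\cE(a^+,W^+)\le(a+\alpha)\val(f)-\ip{W+\alpha z}{v(f)}+\delta_\Lambda
\le\cE(a,W)+\alpha\,\val(f)-\alpha\ip z{v(f)}+\delta_\Lambda.
\]
Adding Part 1 of Lemma~\ref{lem:update},
\begin{equation}
\label{eq:step}
\cE(a^+,W^+)+\Phi(\sigma^+)\le\cE(a,W)+\Phi(\sigma)+\alpha\,\val(f)-\frac Q{2p}+\delta_\Lambda.
\end{equation}
By Part 3 of Lemma~\ref{lem:call} and Part 3 of Lemma~\ref{lem:update},
\[
\delta_\Lambda\le\frac{R_\Lambda}{8p^2}\le\frac1{8p^2}\Big(\frac m\Lambda+13Q+5\sum_im_i\ln\frac{W_i^+}{W_i}\Big).
\]
Sum this over the iterations.
Since $1\le W_i\le\ee^{2p}$, the sums $\sum_im_i\ln(W_i^+/W_i)$ telescope to at most $2pm$.
Also $\sum_t1/\Lambda^{(t)}\le(\ln U)/(2p)\le1$, and $13/(8p^2)\le1/(4p)$.
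Hence
\[
\sum_t\delta_\Lambda^{(t)}\le\frac1{4p}\sum_tQ^{(t)}+m.
\]
Initially $\cE\le4pm$ and $\Phi\le m$.
At the end $\Phi\ge-m\ln(1+a)\ge-pm/2$.
Summing \eqref{eq:step} now gives the first inequality of \eqref{eq:key}.

For the second, note that
\begin{equation}
\label{eq:slack}
\sum_t\alpha^{(t)}v_i(f^{(t)})=1-\sigma_i\le1.
\end{equation}
So Part 1 of Lemma~\ref{lem:duality} gives $\sum_t\alpha^{(t)}\val(f^{(t)})\le a\cdot\opt+m/2$.

Inequality \eqref{eq:key} is the remaining condition for the new state to be good, which completes the induction.
Since $\cE(a,W)\ge a\cdot\opt$ by Lemma~\ref{lem:duality}, it also gives $\sum_tQ^{(t)}\le24p^2m$.
Part 3 of Lemma~\ref{lem:update} then bounds $\sum_tJ^{(t)}$ by $O(p^2m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First assume that $m/2\le\opt\le m$.
Every $\Lambda$ is at most $2p(2p+T)$.
By Lemmas~\ref{lem:iteration} and~\ref{lem:total}, the iterations take total time
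\[
m^{o(1)}\Big(Tm+2p(2p+T)\sum_t\big(Q^{(t)}+J^{(t)}\big)\Big)=m^{1+o(1)}\epsilon^{-1/2}.
\]
The final weights are polynomially bounded, so the Laplacian solve takes $m^{1+o(1)}$ time.

Let $\cE=\cE(a,W)$ at the end.
Lemma~\ref{lem:duality} gives $\obj(x)\le(\cE+m)/a$ and $\cE\ge am/2$.
The flow $\hat f$ is a convex combination of the $f^{(t)}$ and of the zero flow, which has weight $1/(a+1)$.
As $v_i$ is convex and $v_i(0)=-1$, \eqref{eq:slack} gives $v(\hat f)\le0$.
So $\val(\hat f)\le\opt$ by Lemma~\ref{lem:duality}.
As $\val$ is concave and $\val(0)=0$, \eqref{eq:key} gives $\val(\hat f)\ge(\cE-5pm)/(a+1)$.
Since $a\ge T^2/2\ge50p/\epsilon$,
\[
\frac{\obj(x)}{\val(\hat f)}\le\frac{(1+1/a)(1+2/a)}{1-10p/a}\le1+\epsilon.
\]

It remains to remove the assumption on $\opt$.
Multiply the rows of $C$ and $b$ in $S_0$ by $\sqrt\theta$, and all other rows by $\theta$.
This multiplies $\obj$ by $\theta$.
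It also multiplies dual values by $\theta$, if we replace $f_0$ by $\sqrt\theta f_0$.
Among $O(\log m)$ powers of two there is a $\theta$ that puts $\opt$ in $[m/2,m]$.
Run the algorithm for each of them, and abandon any run that exceeds the time bound or the numerical ranges proved above.
Return any pair $x,\hat f$ with $v(\hat f)\le0$ and $\obj(x)\le(1+\epsilon)\val(\hat f)$.
The correct $\theta$ produces such a pair.
\end{proof}

\section{Other Variants}
\label{sec:variants}

General SDD matrices are handled by the double cover of Gremban \cite{Gre96}.

\begin{proof}[Proof of Corollary~\ref{cor:sdd}]
Each $\|x-s_i\|_{L_i}^2$ is a sum of squares of terms of three kinds, with $O(m)$ terms in all.
Introduce two vertices $u^+$ and $u^-$ for each variable $x_u$, with potentials $x_u^+$ and $x_u^-$.
Replace each term by edges of the same group, as follows:
\begin{align*}
c(x_u-x_v-o)\quad&\longrightarrow\quad\tfrac c{\sqrt2}(x_u^+-x_v^+-o)\ \text{ and }\ \tfrac c{\sqrt2}(x_v^--x_u^--o),\\
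c(x_u+x_v-o)\quad&\longrightarrow\quad\tfrac c{\sqrt2}(x_u^+-x_v^--o)\ \text{ and }\ \tfrac c{\sqrt2}(x_v^+-x_u^--o),\\
c(x_u-o)\quad&\longrightarrow\quad\tfrac c2(x_u^+-x_u^--2o).
\end{align*}
The new objective equals the old one at points of the form $(x,-x)$.
It is convex, and it is invariant under $(x^+,x^-)\mapsto(-x^-,-x^+)$.
So the old objective at $(x^+-x^-)/2$ is at most the new one at $(x^+,x^-)$, and the two minima agree.

For integer data, every $c$ is at least $1$ and every offset $o$ is an integer.
If the signed offsets sum to zero around every cycle, then a spanning forest gives a solution of value $0$ in linear time.
Otherwise some cycle has a sum of magnitude at least $1$.
Every solution then has a residual of magnitude $\Omega(1/m)$ on that cycle, so $\opt=\Omega(m^{-2})$.
The instance is therefore polynomially bounded, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
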